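\documentclass{amsart}

\title[Fatou-Bieberbach Domains with Small Boundaries]{Fatou-Bieberbach
Domains with $(2k-2)$-Dimensional Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\epsilon}

\begin{document}

\begin{abstract}
We determine how small the boundary of a Fatou-Bieberbach domain in
$\CC^k$ can be when $k\ge3$. We construct such a domain whose complement
is a countable union of locally closed complex hypersurfaces. The
complement is thus pluripolar, and the boundary has Hausdorff dimension
$2k-2$, the least possible value. In particular the lower bound $2k-1$,
which Peters and Wold proved for Runge domains, fails in general.
\end{abstract}

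\maketitle

\section{Introduction}

A Fatou-Bieberbach domain is a proper subdomain of $\CC^k$ that is
biholomorphic to $\CC^k$. The classical examples are basins of attraction
of automorphisms \cite{rr}, and a good deal is known about the possible
sizes of their boundaries. In $\CC^2$, Stens\o nes \cite{st} found a
domain with smooth boundary, Wolf \cite{wo} obtained every Hausdorff
dimension strictly between $3$ and $4$, and Peters and Wold \cite{pw}
reached dimension $4$.

Peters and Wold also asked whether the dimension can drop below $3$. They
showed that in $\CC^k$ it is at least $2k-1$ if the domain is Runge, and
at the time no other Fatou-Bieberbach domains were known. Non-Runge
domains were later constructed by Wold \cite{wd2}; see \cite{hkr} for
recent generalizations. These examples omit a closed complex
hypersurface. Since they are simply connected, every small circle around
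that hypersurface meets the complement, which therefore still has
dimension at least $2k-1$.

We will prove that for $k\ge3$ the whole complement can be much smaller:

\begin{theorem}\label{main}
Let $k\ge3$. There is a Fatou-Bieberbach domain $\Omega\subset\CC^k$
whose complement is a disjoint union of countably many locally closed
complex submanifolds of dimension $k-1$. In particular
$\partial\Omega=\CC^k\setminus\Omega$ is pluripolar, and has Hausdorff
dimension $2k-2$ near each of its points.
\end{theorem}

The dimension cannot be lowered. A biholomorphism $\Omega\to\CC^k$ tends
to infinity at $\partial\Omega$, while closed sets of zero
$(2k-2)$-dimensional measure are removable for holomorphic functions
\cite{sh}. We will also see that every complex line that meets our domain
is contained in it up to a countable set. Our method does not reach
$k=2$, the dimension in which the question of \cite{pw} was posed, and
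that case remains open.

We do not look for $\Omega$ inside a given $\CC^3$. Instead we start with
$\Omega=\CC^3$ and add hypersurfaces to it one at a time, in such a way
that the union is again $\CC^3$. The construction uses two surfaces in
$\CC^3$, a cubic and a quadric:
$$
P=\{(x,y,z)\mid(1-xy)z=x-1\},\qquad Q=\{(t,m,v)\mid tv=m(m-1)\}.
$$
The threefold $Q\times\CC$ is $\CC^3$ with one hypersurface added. We
will show that it is also $P\times\CC$ with one hypersurface added. The
following theorem allows us to repeat this step.

\begin{theorem}\label{iso}
The manifolds $P\times\CC$ and $Q\times\CC$ are biholomorphic.
\end{theorem}

Its proof rests on the fact that $P$ parametrizes the solutions of the
first Painlev\'e equation. From Theorem \ref{iso} we obtain maps that
play the part of the contractions in a non-autonomous basin:

\begin{theorem}\label{step}
Let $X=Q\times\CC$. There is a Runge domain $U\subset X$, biholomorphic
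to $\CC^3$, with the following property. For every compact
$\OO(X)$-convex set $L$ there is an injective holomorphic map $f:X\to X$
such that $X\setminus f(X)$ is a smooth closed hypersurface and $f(L)$ is
an $\OO(X)$-convex subset of $U$.
\end{theorem}

For a suitable sequence of such maps the direct limit is $\CC^3$, and
this gives Theorem \ref{main}.

Recall that a manifold has the \emph{density property} of Varolin
\cite{v1} if its complete holomorphic vector fields generate a dense Lie
subalgebra of all holomorphic vector fields. We will use the following
form of the theorem of Anders\'en and Lempert \cite{al} and Forstneri\v c
and Rosay \cite{fr}; see \cite[Theorem 1.5]{fk}.

\begin{theorem}\label{AL}
Let $X$ be a Stein manifold with the density property, and let
$\Phi_\tau$, $\tau\in[0,1]$, be a continuous family of injective
holomorphic maps from a neighborhood of a compact set $Z\subset X$ into
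$X$, with $\Phi_0$ the inclusion. If every $\Phi_\tau(Z)$ is
$\OO(X)$-convex, then $\Phi_1$ is a uniform limit on $Z$ of automorphisms
of $X$ that are isotopic to the identity through automorphisms.
\end{theorem}

The earlier work closest to ours is the construction of Runge tubes by
Forstneri\v c and Wold \cite{fw}, from which we take the idea of applying
Theorem \ref{AL} to thin tubular neighborhoods. Their theorem embeds
$Q\times\CC$ in $\CC^3$. It therefore already yields a Fatou-Bieberbach
domain whose boundary is a complex hypersurface near some points, but it
gives no upper bound on the rest of the boundary. Direct limits of
non-Runge embeddings were used by Wold \cite{wd3}. Theorem \ref{iso} is
in the spirit of Danielewski's counterexample to cancellation \cite{da},
and the back-and-forth argument in its proof is modeled on Elliott's
approximate intertwining \cite{el}.

Section 2 fixes the terminology. In Section 3 we show that an isotopy of
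pieces of hypersurfaces can be made holomorphically convex by a small
perturbation. Theorems \ref{iso}, \ref{step} and \ref{main} are proved in
Sections 4, 5 and 6. The last section describes an obstruction in
dimension two.

\section{Preliminaries}

We use the standard theory of Stein manifolds, as found in \cite{fo},
without further reference. Compositions are often written as products. We
write $B(R)$ for the ball of radius $R$ in $\CC^3$ and $\Delta(r)$ for
the disc of radius $r$ in $\CC$, both centered at the origin.

The $\OO(V)$-hull of a compact set $Z\subset V$ is denoted by
$\widehat Z_V$, and \emph{convex} will always mean holomorphically
convex. If $X$ is Stein and $V\subset X$ is an open set containing
$\widehat Z_X$, then:
\begin{enumerate}
\item[(H1)] $\widehat Z_V=\widehat Z_X$, by the Oka-Weil theorem.
\item[(H2)] $V$ contains a compact convex neighborhood of $\widehat Z_X$.
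Hence $V$ contains the hull of every compact set that lies sufficiently
near $Z$.
\end{enumerate}

An \emph{embedding} of a compact set $L\subset Y$ into $X$ is an
injective holomorphic immersion of a neighborhood of $L$. We call it
\emph{convex} if the image of $L$ is convex in $X$. By (H1) we have:
\begin{enumerate}
\item[(H3)] If $\dim Y=\dim X$, a convex embedding of $L$ maps each
subset of $L$ that is convex in $Y$ onto a convex subset of $X$.
\end{enumerate}
An \emph{isotopy} is a continuous family of embeddings, defined on a
common neighborhood and parametrized by $[0,1]$. A perturbation of an
embedding is \emph{small} if it is uniformly small on a fixed
neighborhood of the compact set.

From now on $S$ and $S'$ each stand for one of the surfaces $P$ and $Q$.
Both are smooth hypersurfaces of $\CC^3$, so their canonical bundles are
trivial. By the Oka-Grauert principle their tangent bundles are trivial
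as well. Both are simply connected, since each contains $\CC^2$ as the
complement of a curve. This is part of Lemma \ref{charts}, whose proof
does not depend on Sections 2 and 3.

\begin{lemma}\label{density}
The manifold $X=S\times\CC$ has the density property.
\end{lemma}

\begin{proof}
We use a standard bracket identity, compare \cite{v1,kk}. Let
$R(z_1,z_2,z_3)$ be the polynomial defining $S$. The three fields
$\theta=R_{z_i}\partial_{z_l}-R_{z_l}\partial_{z_i}$, $i<l$, span $TS$.
Each preserves the third coordinate, and is affine on the level sets of
that coordinate because $R$ has degree at most $2$ in any pair of
variables. So these fields are complete. Let $w$ be the coordinate on
$\CC$. For $h\in\OO(S)$ and $n\ge0$ we have
$$
[h\partial_w,w^{n+1}\theta]-[hw\partial_w,w^n\theta]=hw^n\theta,
$$
and the four fields on the left are complete. Hence the closed Lie
algebra generated by the complete fields contains $\OO(X)\theta$. It is
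invariant under $w\mapsto w+h$, so it also contains
$\OO(X)(\theta+\theta(h)\partial_w)$. Taking for $h$ the coordinate
functions, we find that it contains the module generated by finitely many
fields that span $TX$. By Cartan's Theorem B this module contains all
holomorphic vector fields.
\end{proof}

The letter $K$ will denote a set $S\cap\overline{B(R)}$, with $R$ larger
than the finitely many critical values of the norm on $S$. Thus $K$ is
convex and has a basis of simply connected neighborhoods. A \emph{box} is
a set $L=K\times\overline{\Delta(r)}\subset S\times\CC$, and the
\emph{core} of an embedding $\Theta$ of $L$ is the embedding
$\Theta(\cdot,0)$ of $K$. We put $\lambda_\e(p,w)=(p,\e w)$.

Let $X=S'\times\CC$, and let $\rho$ be a holomorphic retraction onto $X$
of a neighborhood of $X$ in $\CC^4$. Applying $\rho$ to a linear
homotopy, we can join an embedding to any small perturbation of it
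through small perturbations.

A \emph{tube} around an embedding $j:K\to X$ is an embedding of
$K\times\{0\}\subset S\times\CC$ that extends $j$. The normal bundle of
$j$ is trivial, since the canonical bundles of $S$ and $X$ are. A
trivialization lifts to a vector field $\theta$ along $j$, and then
$\rho(j+w\theta)$ is a tube. Around an isotopy $j_\tau$ there is a
continuous family of tubes. Indeed, we can normalize $\theta$ by fixed
volume forms at finitely many times, and patch these fields by a fine
partition of unity in $\tau$.

\begin{lemma}\label{tubes}
Let $L=K\times\overline{\Delta(r)}$ be a box, and consider embeddings
into $X$.

\textup{(a)} A small perturbation of a convex embedding of $K$ is convex.
If $\Theta_\tau$ is a continuous family of tubes around convex embeddings
of $K$, then for small $\e>0$ all the maps $\Theta_\tau\lambda_\e$ are
convex embeddings of $L$.

\textup{(b)} Two embeddings of $L$ whose cores are joined by an isotopy
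$j_\tau$ are isotopic. If these two embeddings and all $j_\tau$ are
convex, then they are isotopic through convex embeddings.
\end{lemma}

\begin{proof}
(a) Let $\Theta$ be a tube around a convex embedding $j$. The images of
all tubes $\Theta'$ close to $\Theta$ contain a fixed neighborhood of
$j(K)$. By (H2) this neighborhood contains the hull of
$\Theta'\lambda_\e(L)$, if $\Theta'$ is close enough to $\Theta$ and
$\e\ge0$ is small. The set $\lambda_\e(L)$ is convex in $S\times\CC$, so
its image is convex by (H1). The case $\e=0$ gives the first statement,
and compactness of $[0,1]$ gives the second.

(b) Any two tubes $\Theta,\widetilde\Theta$ around the same $j$ can be
joined through tubes around $j$. Indeed, the maps
$\lambda_\e^{-1}\Theta^{-1}\widetilde\Theta\lambda_\e$ converge, as
$\e\to0$, to a map $(p,w)\mapsto(p,c(p)w)$, and $c$ has a logarithm near
$K$. So there is a continuous family of tubes $\Theta_\tau$ around
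$j_\tau$ for which $\Theta_0$ and $\Theta_1$ are the given embeddings.
For small $\e$ the maps $\Theta_\tau\lambda_\e$ form an isotopy of $L$,
and $\Theta_i\lambda_\e$ is joined to $\Theta_i$ by the maps
$\Theta_i\lambda_\delta$, $\e\le\delta\le1$. The statement about
convexity follows from (a) and (H3).
\end{proof}

\section{Convex Isotopies}

Theorem \ref{AL} needs convexity at every time, and the isotopies that we
will write down are not known to have this property. In codimension one
this can be repaired. As before, $K\subset S$ and $X=S'\times\CC$.

\begin{proposition}\label{convex}
Every isotopy $j_\tau:K\to X$ has arbitrarily small perturbations that
consist of convex embeddings.
\end{proposition}

\begin{proof}
We write $Z_\tau=j_\tau(K)$, and hulls without a subscript are taken in
$X$.

\smallskip
\emph{Step 1.} We first perturb the isotopy so that, for some
non-constant $\ell\in\OO(X)$ and all $\tau$,
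\begin{equation}\label{finite}
\text{every level set of $\ell$ meets }\widehat Z_\tau\setminus Z_\tau
\text{ in a finite set.}
\end{equation}
This is done by an algebraic approximation, in the spirit of \cite{dls}.

Write $j_\tau=(f_\tau,g_\tau)$. The bundle $TS'$ is trivial and is a
direct summand of $S'\times\CC^3$. So there is a holomorphic map
$M:S'\to\mathrm{Hom}(\CC^3,\CC^2)$ that is invertible on each tangent
plane. For $p$ near $K$, the point $p'=f_\tau(p)$ is a non-degenerate
solution in $S'$ of
$$
M(f_\tau(p))\,(p'-f_\tau(p))=0.
$$
By the theorems of Oka-Weil and Weierstrass we approximate the
coefficients of this affine equation by polynomials in $(\tau,p)$, for
$\tau\in[0,1]$ and $p$ near $K$. Call the resulting polynomial map
$A(\tau,p,p')$. Choose linear forms $\mu_1,\mu_2$ such that
$\|p\|\le C(1+|\mu_1(p)|+|\mu_2(p)|)$ on $S$. Let $d>\deg A$, and for
small $\e>0$ put
$$
\Gamma=\{(\tau,p,p')\in\CC\times S\times S'\mid
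A(\tau,p,p')=\e\,(\mu_1(p)^d,\mu_2(p)^d)\}.
$$
Every component of $\Gamma$ has dimension at least $3$. By the choice of
$d$ the projection $\Gamma\to\CC\times S'$ is proper, so it is a finite
branched covering. By the implicit function theorem, for $\tau$ in a
complex neighborhood of $[0,1]$ the slice $\Gamma_\tau$ contains the
graph over a neighborhood of $K$ of a map $\tilde f_\tau$, which for real
$\tau$ is close to $f_\tau$.

Approximate $g_\tau(p)$ by a polynomial $\tilde g(\tau,p)$. After adding
a small linear form in $p$ we may assume that $\tilde g$ separates the
points of one unbranched fiber of $\Gamma$. Let $p_1,\dots,p_N$ be the
points over a generic $(\tau,p')$, and put $w_i=\tilde g(\tau,p_i)$. Then
$$
D(\tau,p')=\prod_{i\ne l}(w_i-w_l)
$$
is a regular function on $\CC\times S'$ that is not identically zero. For
$h\in\OO(S\times S')$ the function
$$
\tilde h(\tau,p',w)=D(\tau,p')\sum_i h(p_i,p')\prod_{l\ne i}
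\frac{w-w_l}{w_i-w_l}
$$
is locally bounded, so it is holomorphic on $\CC\times X$. It satisfies
\begin{equation}\label{lagrange}
\tilde h(\tau,p',\tilde g(\tau,p))=D(\tau,p')\,h(p,p')
\quad\text{on }\Gamma.
\end{equation}

Choose a non-zero linear form $\ell(p')$ such that $(\tau,\ell)$ is
generically finite on every component of $\{D=0\}$ on which $\tau$ is not
constant. A generically finite morphism of surfaces has only finitely
many infinite fibers. So for all but finitely many $\tau$, the function
$\ell$ has finite fibers on $\{D(\tau,\cdot)=0\}$. We replace $[0,1]$ by
a nearby parallel segment that avoids the exceptional values, and we
replace $j_\tau$ by $(\tilde f_\tau,\tilde g(\tau,\cdot))$.

Now fix $\tau$. The map $J(p,p')=(p',\tilde g(\tau,p))$ is finite on
$\Gamma_\tau$. Its image is a closed subvariety of $X$ that contains
$Z_\tau$, and hence contains $\widehat Z_\tau$. Let $G$ be the graph of
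$\tilde f_\tau$ over $K$, which is convex in $S\times S'$. Suppose that
$(p,p')\in\Gamma_\tau$ and $J(p,p')\in\widehat Z_\tau$. Applying
\eqref{lagrange} to the powers of $h$ gives
$$
|D(\tau,p')|\,|h(p,p')|^n\le\max_G|D(\tau,\cdot)|\cdot\max_G|h|^n
$$
for all $n$ and all $h$. If $D(\tau,p')\ne0$ it follows that
$(p,p')\in G$, and so $J(p,p')\in Z_\tau$. Therefore
$\widehat Z_\tau\setminus Z_\tau$ lies in
$J(\Gamma_\tau)\cap\{D(\tau,\cdot)=0\}$, which proves \eqref{finite}.

\smallskip
\emph{Step 2.} We now cut the hulls by pieces of level sets of $\ell$.
Take a continuous family of tubes $\Theta_\tau$ around $j_\tau$, with
open images $V_\tau$, and put
$\nu_\tau=w\circ\Theta_\tau^{-1}\in\OO(V_\tau)$.

Fix $\tau_0$ and write $Z=Z_{\tau_0}$. Let $z\in\widehat Z\setminus Z$.
By \eqref{finite} there is a small ball $O$ around $z$, disjoint from
$Z$, such that $\partial O\cap\{\ell=\ell(z)\}$ is disjoint from
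$\widehat Z$. It is then disjoint from a Stein neighborhood $W_z$ of
$\widehat Z$, so that
$$
\Pi_z=W_z\cap O\cap\{\ell=\ell(z)\}
$$
is closed in $W_z$. Solving a first Cousin problem, we find
$e_z\in\OO(W_z\setminus\Pi_z)$ such that $e_z-1/(\ell-\ell(z))$ is
holomorphic near $\Pi_z$. On some neighborhood of $z$ we have
$|e_z|>\max_Z|e_z|$.

Finitely many of these neighborhoods cover
$\widehat Z\setminus V_{\tau_0}$. Let $W$ be the intersection of the
corresponding $W_z$, and let $\Pi$ be the union of the sets $W\cap\Pi_z$.
(If no points are needed, take $W=X$ and $\Pi=\emptyset$.) Then the hull
of $Z$ in $W\setminus\Pi$ lies in $V_{\tau_0}$.

Near each of its points, $\Pi$ coincides with a level set of $\ell$. So
there is an $e\in\OO(W\setminus\Pi)$ such that $e-1/(\ell-\ell(z))$ is
holomorphic near each $z\in\Pi$. The graph of $e$ is a closed submanifold
of $W\times\CC$. Hence $W\setminus\Pi$ is Stein, and the polynomials in
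$e$ with coefficients in $\OO(W)$ are dense in $\OO(W\setminus\Pi)$.

Let $N$ be the hull in $W\setminus\Pi$ of a small compact neighborhood of
$Z$. By (H2), for all $\tau$ near $\tau_0$ we have
\begin{equation}\label{data}
Z_\tau\subset N^\circ,\qquad N\subset V_\tau,\qquad\widehat N\subset W.
\end{equation}

\smallskip
\emph{Step 3.} Cover $[0,1]$ by the relative interiors of finitely many
compact intervals $I_i$, with data $W_i,\Pi_i,e_i,N_i$ such that
\eqref{data} holds on $I_i$. There is a neighborhood $U_0$ of
$K\times\{0\}$ with $\Theta_\tau(U_0)\subset N_i$ whenever $\tau\in I_i$.

Let $\delta>0$. Take a fine finite partition of unity $\{\chi_l\}$ on
$[0,1]$, with the support of $\chi_l$ contained in some $I_{i(l)}$. By
the Oka-Weil theorem there are polynomials $\psi_l$ in $e_{i(l)}$, with
coefficients in $\OO(W_{i(l)})$, such that
$$
|\psi_l-\nu_\tau|<\delta\ \text{ on }N_{i(l)}\quad
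\text{whenever }\chi_l(\tau)\ne0.
$$
By adding small multiples of high powers of $e_{i(l)}$, we arrange that
the $\psi_l$ have distinct positive degrees and that their leading
coefficients are non-zero constants. Put
$$
\Psi_\tau=\sum_l\chi_l(\tau)\psi_l,\qquad W^\tau=\bigcap_lW_{i(l)},
\qquad\Pi^\tau=W^\tau\cap\bigcup_l\Pi_{i(l)},
$$
where $l$ runs over the indices with $\chi_l(\tau)\ne0$. Near a point
$z\in\Pi^\tau$, the singular terms of $\Psi_\tau$ are distinct negative
powers of $\ell-\ell(z)$ times non-vanishing holomorphic functions. So
$\Psi_\tau$ tends to infinity at $z$. Its zero set is therefore a closed
subvariety of the Stein manifold $W^\tau$ that misses $\Pi^\tau$.

On $U_0$ the function $\Psi_\tau\circ\Theta_\tau$ depends continuously on
$\tau$ and differs from $w$ by less than $\delta$. For small $\delta$ it
vanishes on the graph of a small holomorphic function $u_\tau$, defined
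on a fixed neighborhood of $K$. Then
$j'_\tau(p)=\Theta_\tau(p,u_\tau(p))$ is a small perturbation of
$j_\tau$.

It remains to check that $Z'=j'_\tau(K)$ is convex. Let $i=i(l)$ with
$\chi_l(\tau)\ne0$. We have $Z'\subset N_i$ for every such $i$, so
$\widehat{Z'}\subset W^\tau$ by \eqref{data}. By (H1), $\widehat{Z'}$
lies in the subvariety $\{\Psi_\tau=0\}$, and hence in
$W_i\setminus\Pi_i$. By (H1) again it equals the hull of $Z'$ in
$W_i\setminus\Pi_i$, which lies in $N_i\subset V_\tau$. So it equals the
hull of $Z'$ in $V_\tau$. That hull is $Z'$, because the graph of
$u_\tau$ over $K$ is convex in $S\times\CC$.
\end{proof}

\begin{corollary}\label{move}
Let $L=K\times\overline{\Delta(r)}$ be a box.

\textup{(a)} If $j$ embeds $K$ into an open set $O\subset X$, then there
is a convex embedding of $L$ into $X$, with image in $O$, whose core is
isotopic to $j$.

\textup{(b)} If $\Theta_0,\Theta_1:L\to X$ are convex embeddings with
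isotopic cores, then there are automorphisms $\Phi$ of $X$, isotopic to
the identity, for which $\Phi\Theta_0$ is arbitrarily close to $\Theta_1$
on $L$.
\end{corollary}

\begin{proof}
For (a), apply Proposition \ref{convex} to the constant isotopy and use
Lemma \ref{tubes}(a). For (b), Proposition \ref{convex} and Lemma
\ref{tubes}(a) show that the cores are isotopic through convex
embeddings. By Lemma \ref{tubes}(b) so are $\Theta_0$ and $\Theta_1$. Now
Lemma \ref{density} and Theorem \ref{AL} apply.
\end{proof}

\section{The Cubic and the Quadric}

The quadric $Q$ is the union of two copies of $\CC^2$, namely the
complements of the lines $\{t=0,m=1\}$ and $\{t=0,m=0\}$. They have
coordinates $(t,s)$ and $(t,\tilde s)$, where $s=m/t$ and
$\tilde s=(m-1)/t$, and they are glued over $t\ne0$ by
\begin{equation}\label{Qcharts}
\tilde s=s-1/t.
\end{equation}

The cubic $P$ also contains $\CC^2$, but in a transcendental way. We need
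the following facts about the first Painlev\'e equation
$\ddot q=6q^2-\tau$.

\begin{theorem}\label{painleve}
Every local solution extends to a meromorphic function on $\CC$. The
solutions with a pole at $0$ have the form
$\tau^{-2}+\frac16\tau^3+b\tau^4+\cdots$, and there is exactly one for
each $b\in\CC$. The Stokes multipliers define a bijection from the set of
all solutions onto the surface
$$
\{\sigma\in\CC^5\mid 1+\sigma_n\sigma_{n+1}=-i\sigma_{n+3},\ n\in\ZZ/5\}.
$$
For each $\tau_0$ they are holomorphic functions of
$(q(\tau_0),\dot q(\tau_0))\in\CC^2$.
\end{theorem}

See \cite[Section 2]{ma}; the bijectivity goes back to Kapaev and Kitaev
\cite{kapk}. The last statement is the holomorphic dependence of Stokes
multipliers on the coefficients of the associated linear equation
\cite{fikn}. The surface in the theorem is isomorphic to $P$, by
$$
(\sigma_0,\dots,\sigma_4)=i\,(x,\ y,\ -z,\ 1-xy,\ 1+yz).
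$$

The next lemma shows that $P$ and $Q$ arise from $\CC^2$ in almost the
same way. For $P$ the coordinates are those of Okamoto's space of initial
conditions \cite{ok}.

\begin{lemma}\label{charts}
For $S=P$ and for $S=Q$ there are a smooth closed curve $C\subset S$, a
biholomorphism $(q,s):S\setminus C\to\CC^2$, and coordinates $(\xi,\eta)$
on a neighborhood of $C$ that identify $C$ with $\{0\}\times\CC$, such
that
\begin{equation}\label{pole}
q=\xi^{-2},\qquad s=\gamma_S(\xi)+\xi^3\eta.
\end{equation}
Here $\gamma_P=-2\xi^{-3}+\frac12\xi^2$ and
$\gamma_Q=\xi^{-1}+\frac12\xi^2$.
\end{lemma}

\begin{proof}
For $Q$ let $C=\{t=0,m=1\}$ and $q=s^2-t$. Substituting \eqref{pole} and
using \eqref{Qcharts} gives
$$
t=\xi+2\xi^2\eta+O(\xi^4),\qquad\tilde s=2\eta+O(\xi).
$$
So \eqref{pole} defines a local biholomorphism $\CC^2\to Q$ that maps
$\{\xi=0\}$ bijectively onto $C$.

We identify $P$ with the set of solutions of the Painlev\'e equation. Let
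$C$ be the set of solutions with a pole at $0$. By Theorem
\ref{painleve}, $(q,s)=(q(0),\dot q(0))$ maps the open set $P\setminus C$
biholomorphically onto $\CC^2$. The substitution
$$
q=\xi^{-2},\qquad
\dot q=-2\xi^{-3}+\tfrac12\tau\xi+\tfrac12\xi^2+\xi^3\eta
$$
turns the equation into the polynomial system
$$
\dot\xi=1-\tfrac14\xi^4(\tau+\xi+2\xi^2\eta),\qquad
\dot\eta=\tfrac18\xi(\tau+\xi+2\xi^2\eta)(\tau+2\xi+6\xi^2\eta).
$$
Send an initial value $(\xi,\eta)$ at time $0$ to the solution
$\xi(\tau)^{-2}$. This map $\CC^2\to P$ is a local biholomorphism, as one
sees by flowing to a nearby time $\tau_0$ at which $\xi\ne0$. It is given
by \eqref{pole} for $\xi\ne0$. It sends $(0,\eta)$ to
$\tau^{-2}+\frac16\tau^3+\frac17\eta\tau^4+\cdots$, so it maps
$\{\xi=0\}$ bijectively onto $C$.

In both cases, two different points with the same image have the form
$(\xi,\eta)$ and $(-\xi,\tilde\eta)$, with
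$\xi^3(\eta+\tilde\eta)=\gamma_S(-\xi)-\gamma_S(\xi)$. So the map is
injective on $\{|\xi^4\eta|<1\}$ for $Q$, and on $\{|\xi^6\eta|<2\}$ for
$P$.
\end{proof}

Note that $dq\wedge ds=-2\,d\xi\wedge d\eta$ is a nowhere vanishing form
on all of $S$.

Now let $\{S,S'\}=\{P,Q\}$. Objects on $S'$ are marked by a prime, except
that we keep the letters $q$ and $\xi$. By Cartan's Theorem B there is a
$\phi\in\OO(S\setminus C)$ with
$$
\phi=\gamma_{S'}(\xi)+\xi^3\eta+O(\xi^4)\quad\text{near }C.
$$
The map $f(q,s)=(q,\phi(q,s))$ extends to a holomorphic map $f:S\to S'$,
which near $C$ has the form
\begin{equation}\label{nearC}
(\xi,\eta)\mapsto(\xi,\eta+O(\xi)).
\end{equation}
Define $\phi'$ and $f':S'\to S$ in the same way. The functions
$$
g=s-\phi'\circ f,\qquad g'=s'-\phi\circ f'
$$
are $O(\xi^4)$, so they are holomorphic on $S$ and $S'$. We put
$$
j=(f,g):S\to S'\times\CC,\qquad j'=(f',g'):S'\to S\times\CC.
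$$
These maps are injective immersions. Off $C$ we recover $q$ and
$s=g+\phi'\circ f$ holomorphically from $j$. Along $C=f^{-1}(C')$ we use
\eqref{nearC}.

The two maps are inverse to each other up to isotopy:

\begin{lemma}\label{inverse}
Let $L'\subset S'\times\CC$ be a box whose interior contains $j(K)$, and
let $\Theta':L'\to S\times\CC$ be an embedding whose core is isotopic to
$j'$. Then $\Theta'j:K\to S\times\CC$ is isotopic to the zero section.
\end{lemma}

\begin{proof}
For $\e\in\CC$ the map $u_\e(q,s)=(q,s-(1-\e)g)$ extends to a holomorphic
map $S\to S$ of the form \eqref{nearC}. We have $u_1=\mathrm{id}$ and
$u_0=f'f$. The function $\phi-\phi\circ u_\e$ is $O(\xi^4)$, so
$$
h_\e=(u_\e,\ \phi-\phi\circ u_\e):S\to S\times\CC
$$
is holomorphic, also in $\e$. The map $h_1$ is the zero section, and
$h_0=j'f$.

For $\e\ne0$ the map $h_\e$ is an injective immersion. Along $C$ this
follows from \eqref{nearC}. Off $C$, the value of $h_\e$ determines $q$
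and $\phi$, hence $f$, and hence $\phi'\circ f=s-g$. It also determines
$s-(1-\e)g$. So it determines $s$, and all of this is holomorphic.

Off $C$, in the coordinates $(q,s,w)$, we have
$$
\partial_\e h_\e|_{\e=0}=g\cdot(\theta\circ f),\qquad\text{where }
\theta=(0,\ 1,\ -\phi_s\circ f')
$$
is a vector field along $j'|_{S'\setminus C'}$. Since
$j'=(q,\phi',s'-\phi\circ f')$, we have $\partial_qj'=(1,*,*)$ and
$\partial_{s'}j'=\phi'_{s'}\theta+(0,0,1)$. Therefore
$$
\det(\partial_qj',\ \theta,\ \partial_{s'}j')=1.
$$
So the class of $\theta$ in the normal bundle of $j'$ is, up to sign, the
trivialization given by the volume forms $dq\wedge ds'$ and
$dq\wedge ds\wedge dw$. In particular this class extends across $C'$
without zeros.

Let $K'$ be the base of $L'$, and let $\Theta$ be a tube around
$j'|_{K'}$ whose derivative in $w$ represents this class. For small $\e$
we can write $\Theta^{-1}h_\e=(f_\e,\nu_\e)$ near $K$. Then $f_0=f$,
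$\nu_0=0$ and $\partial_\e\nu_\e|_{\e=0}=g$. Hence
$$
h_\e=\Theta\lambda_\e j_\e,\qquad\text{where }
j_\e=(f_\e,\nu_\e/\e)\to j\ \text{ as }\e\to0.
$$
Fix a small $\e>0$. Then $\Theta\lambda_\e$ is an embedding of $L'$, and
$j_\e$ is isotopic to $j$ inside $L'$. By Lemma \ref{tubes}(b),
$\Theta\lambda_\e$ is isotopic to $\Theta'$. So $\Theta'j$ is isotopic to
$h_\e$, and hence to $h_1$.
\end{proof}

\noindent
\textbf{Theorem \ref{iso}.} \emph{The manifolds $P\times\CC$ and
$Q\times\CC$ are biholomorphic.}

\begin{proof}
Let $S_n=P$ for odd $n$ and $S_n=Q$ for even $n$. Put $Y_n=S_n\times\CC$,
and let $j_n:S_n\to Y_{n+1}$ be the map $j$ or $j'$ constructed above. We
will find boxes $L_n\subset Y_n$, and convex embeddings
$\Theta_n:L_n\to Y_{n+1}$ with cores isotopic to $j_n$, such that
\begin{equation}\label{intertwine}
L_{n-1}\cup\Theta_n(L_n)\subset L_{n+1}^\circ,\qquad
\|\Theta_{n+1}\Theta_n-\mathrm{id}\|_{L_n}<\e_n.
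\end{equation}
Here $L_0=\emptyset$, both radii of $L_n$ are at least $n$, and the
number $\e_n\in(0,2^{-n})$ may be chosen after $\Theta_n$.

Corollary \ref{move}(a) gives $\Theta_1$. Suppose that we have
$\Theta_n$. Choose $L_{n+1}$ so large that its interior also contains the
whole isotopy from the core of $\Theta_n$ to $j_n$. Let
$\Theta':L_{n+1}\to Y_n$ be a convex embedding whose core is isotopic to
$j_{n+1}$. By (H3), $\Theta'\Theta_n$ is a convex embedding of $L_n$ into
$Y_n$. By Lemma \ref{inverse} its core is isotopic to the core of the
inclusion. Corollary \ref{move}(b) gives an automorphism $\Phi$ such that
$\Theta_{n+1}=\Phi\Theta'$ satisfies \eqref{intertwine}. Since $\Phi$ is
isotopic to the identity, the core of $\Theta_{n+1}$ is still isotopic to
$j_{n+1}$. This completes the induction.

For $n\ge3$ we choose $\e_n$ so small that every $z\in L_{n-2}$ has the
form $\Theta_{n+1}\Theta_n(z')$, with $z'\in L_n$ and
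$\|\Theta_n(z')-\Theta_n(z)\|<2^{-n}$. This is possible because
$L_{n-2}\subset L_n^\circ$. Then
$\Theta_{n+2}(z)=\Theta_{n+2}\Theta_{n+1}(\Theta_n(z'))$ lies within
$\e_{n+1}$ of $\Theta_n(z')$, and so
$$
\|\Theta_{n+2}-\Theta_n\|_{L_{n-2}}<2^{1-n}.
$$
Thus the odd and the even maps converge locally uniformly to holomorphic
maps $P\times\CC\to Q\times\CC$ and $Q\times\CC\to P\times\CC$. By
\eqref{intertwine} these are inverse to each other.
\end{proof}

\section{Adding a Hypersurface}

Let $T$ be obtained from two copies of $\CC^3$, with coordinates
$(t,a,b)$ and $(t,\tilde a,\tilde b)$, by gluing them over $t\ne0$
according to
$$
\tilde a=\frac{at-1}{t^2},\qquad\tilde b=tb.
$$
The functions $s=a+tb$ and $\tilde s=t\tilde a+\tilde b$ satisfy
\eqref{Qcharts}. The two charts also have the coordinates $(t,s,b)$ and
$(t,\tilde s,-\tilde a)$, and $-\tilde a=b-\tilde s/t$. So $T$ is a
principal $\CC$-bundle over $Q$. Since $Q$ is Stein, we get
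$T\cong Q\times\CC$.

In this section we write $F=1-xy$, so that $Fz=x-1$ on $P$.

\begin{lemma}\label{add}
There is an injective holomorphic map $\iota:P\times\CC\to T$ such that:

\textup{(a)} The complement of its image is a smooth closed hypersurface.

\textup{(b)} The map $\iota(\cdot,0)$ embeds $P$ as a closed submanifold.

\textup{(c)} There is a point $o\in T$ such that, on every $K\subset P$,
the map $\iota(\cdot,0)$ is isotopic to embeddings into arbitrarily small
neighborhoods of $o$.
\end{lemma}

\begin{proof}
We define $\iota(x,y,z,w)$ by
\begin{align*}
(t,a,b)&=\Big(xF,\ 1+\frac yF,\ \frac{1+w}F\Big)&&\text{where }F\ne0,\\
(t,\tilde a,\tilde b)&=\Big(xF,\ \frac z{x^2},\ x(1+w)\Big)
&&\text{where }x\ne0.
\end{align*}
The two sets cover $P\times\CC$. The formulas agree on the overlap,
because $at-1=(x-1)F=zF^2$.

In the first formula $1-t(a-1)=F$. So it maps $\{F\ne0\}$
biholomorphically onto $\{t(a-1)\ne1\}$, with inverse $x=t/F$,
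$y=(a-1)F$, $w=bF-1$. In the second formula $1-t\tilde a=1/x$. So it maps
$\{x\ne0\}$ biholomorphically onto $\{t\tilde a\ne1\}$. The points with
$F=0$ are sent to $t=0$ in the second chart, which lies outside the first
chart, so $\iota$ is injective. On the overlap of the charts we have
$1-t(a-1)=t(1-t\tilde a)$. Hence the complement of the image is given by
$t(a-1)=1$ in the first chart and by $t\tilde a=1$ in the second. This
proves (a).

The image of $P\times\{0\}$ is given by $b(1-t(a-1))=1$ in the first
chart and by $\tilde b(1-t\tilde a)=1$ in the second. This proves (b).

To prove (c) we factor $\iota(\cdot,0)$ through $\CC^3$. For
$(x,y,\zeta)\in\CC^3$ with $F\ne0$, put $c=\zeta-2x+x^2$ and define
$\pi(x,y,\zeta)$ in the first chart by
$$
(t,a,b)=\Big(xF+x(1-x)F^2+cF^3,\ \ 1+\frac yF,\ \ \frac1F\Big).
$$
Near $\{F=0\}$ we use the coordinates $(x,F,\zeta)$. There
$a=(1+(x-1)F)/(xF)$, and we find
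$$
t=xF+O(F^2),\qquad
\tilde a=\frac c{x^3}-\frac{(x-1)^2}{x^2}+O(F),\qquad
\tilde b=x+O(F).
$$
So $\pi$ extends to a holomorphic map $\CC^3\to T$. It is a local
biholomorphism along $\{F=0\}$, and maps this set injectively into the
complement of the first chart.

Where $F\ne0$, the pair $(a,b)$ determines $F$ and $y$. If $y\ne0$ it
also determines $x$, and then $t$ determines $\zeta$. On the other hand
$\pi(x,0,\zeta)=(\zeta,1,1)$, and $da=dy$ at these points. It follows
that the only fibers of $\pi$ with more than one point are the lines
$\{y=0,\ \zeta=\text{const}\}$. Moreover $\ker d\pi$ is spanned by
$\partial_x$ on $\{y=0\}$, and is zero elsewhere.

Let $\kappa:P\to\CC^3$ be the map $\kappa(x,y,z)=(x,y,xz+2x-x^2)$. On its
image $c=xz$, and so $t=xF+xF^2(1-x+zF)=xF$. Therefore
$\pi\kappa=\iota(\cdot,0)$.

The homotheties of $\CC^3$ permute the fibers of $\pi$ and preserve
$\ker d\pi$. Since $\pi\kappa$ is an injective immersion, so is
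$p\mapsto\pi(\delta\kappa(p))$ for every $\delta\in(0,1]$. As
$\delta\to0$ these maps converge to $o=\pi(0)$, uniformly on $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
We identify the target $X$ with $T$. By Theorem \ref{AL}, a contraction
of a small coordinate ball around $o$ can be approximated by an
automorphism. This automorphism has an attracting fixed point whose basin
$U$ contains $o$. As in \cite{v2}, the basin is biholomorphic to $\CC^3$
by \cite{rr}, and it is Runge because it is exhausted by the preimages of
the small ball.

By Theorem \ref{iso} we may identify the source $X$ with $P\times\CC$. By
(H3) we may enlarge $L$ to a box $K\times\overline{\Delta(r)}$. By Lemma
\ref{add}(b), $\iota(\cdot,0)$ is a convex embedding of $K$. So for small
$\e>0$ the map $\iota\lambda_\e$ is a convex embedding of $L$.

By Lemma \ref{add}(c) and Corollary \ref{move}(a), there is a convex
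embedding of $L$ with image in $U$ whose core is isotopic to that of
$\iota\lambda_\e$. Corollary \ref{move}(b) then gives an automorphism
$\Phi$ with $\Phi\iota\lambda_\e(L)\subset U$. We take
$f=\Phi\iota\lambda_\e$. Since $\lambda_\e$ is an automorphism of
$P\times\CC$, the complement of the image of $f$ is a smooth closed
hypersurface by Lemma \ref{add}(a).
\end{proof}

\section{Hausdorff Dimension $2k-2$}

We can now prove the main result. The identification of the limit follows
the usual argument for increasing Runge unions of copies of $\CC^k$,
compare \cite{wd1}.

\medskip
\noindent
\textbf{Theorem \ref{main}.} \emph{Let $k\ge3$. There is a
Fatou-Bieberbach domain $\Omega\subset\CC^k$ whose complement is a
disjoint union of countably many locally closed complex submanifolds of
dimension $k-1$. In particular $\partial\Omega=\CC^k\setminus\Omega$ is
pluripolar, and has Hausdorff dimension $2k-2$ near each of its points.}

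\begin{proof}
Let $k=3$. We construct an increasing sequence of manifolds
$$
X_0\subset X_1\subset X_2\subset\cdots,
$$
such that each $H_n=X_n\setminus X_{n-1}$ is a smooth closed hypersurface
of $X_n$. For $n\ge1$ the manifold $X_n$ is a copy of $Q\times\CC$, and
$U_n\subset X_n$ is the domain from Theorem \ref{step}. Since $U_n$ is
Stein and Runge, a compact subset of $U_n$ is convex in $U_n$ if and only
if it is convex in $X_n$. We start with
$$
X_0=(Q\setminus C)\times\CC\cong\CC^3,\qquad X_1=Q\times\CC.
$$
We fix an exhaustion of each $X_n$ by compact sets. Along with the
inclusions we construct biholomorphisms $\alpha_n:U_n\to\CC^3$ and radii
$R_n\ge n+2$, where $\alpha_1$ and $R_1$ are arbitrary.

Suppose that we have $X_n$, $\alpha_n$ and $R_n$. The set
$B_n=\alpha_n^{-1}(\overline{B(R_n)})$ is convex in $X_n$. Choose a
compact convex set $L_n\subset X_n$ that contains $B_n$ and the $n$-th
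member of the exhaustion of each of $X_1,\dots,X_n$. Apply Theorem
\ref{step} to $L_n$, and use the resulting map as the inclusion
$X_n\subset X_{n+1}$.

By (H3), $\beta=\alpha_n^{-1}$ is a convex embedding of
$\overline{B(R_n)}$ into $U_{n+1}\cong\CC^3$. After a translation we may
assume that $\beta(0)=0$. The maps $\tau^{-1}\beta(\tau z)$ then join
$\beta$ to a linear map through convex embeddings. So Theorem \ref{AL}
gives a biholomorphism $\alpha_{n+1}:U_{n+1}\to\CC^3$ with
\begin{equation}\label{close}
\|\alpha_{n+1}-\alpha_n\|_{B_n}<2^{-n-3}.
\end{equation}
We choose $R_{n+1}$ so large that
$\alpha_{n+1}(L_n)\subset B(R_{n+1}-1)$. This completes the induction.

The sets $B_n\subset L_n\subset B_{n+1}^\circ$ exhaust
$X_\infty=\bigcup X_n$. By \eqref{close} the maps $\alpha_n$ converge to
a holomorphic map $\alpha:X_\infty\to\CC^3$, and $\alpha\alpha_n^{-1}$
differs from the identity by at most $1/8$ on $B(R_n)$. By the Cauchy
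estimates, $\alpha\alpha_n^{-1}$ is injective on $B(R_n-1)$ and its image
contains $B(R_n-2)$. So $\alpha$ is injective on every $L_n$, and it is
surjective. Hence $\alpha$ is a biholomorphism.

Therefore $\Omega=\alpha(X_0)$ is a Fatou-Bieberbach domain, and its
complement is the disjoint union of the submanifolds $\alpha(H_n)$. For
$k>3$ we take products with $\CC^{k-3}$.

A countable union of locally closed complex hypersurfaces has no
interior, is pluripolar, and has $\sigma$-finite $(2k-2)$-dimensional
Hausdorff measure. This measure is positive near each point of the union.
The last statement of the theorem follows.
\end{proof}

\begin{corollary}\label{lines}
Let $\Omega\subset\CC^k$ be the domain just constructed.

\textup{(a)} If a complex line $\Lambda$ meets $\Omega$, then
$\Lambda\setminus\Omega$ is countable.

\textup{(b)} Some compact subset of $\Omega$ has a rational hull that is
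not contained in $\Omega$.

\textup{(c)} Every non-empty closed complex hypersurface of $\CC^k$ meets
$\Omega$.
\end{corollary}

\begin{proof}
We regard the $X_n$, multiplied by $\CC^{k-3}$, as open subsets of
$\CC^k$.

(a) Fix a point of $\Lambda\cap\Omega$, and let $\Lambda_n$ be the
component of $\Lambda\cap X_n$ that contains it. Then
$\bigcup\Lambda_n=\Lambda$. The set $\Lambda_n\cap H_n$ is a proper
analytic subset of $\Lambda_n$, so it is discrete. Its complement in
$\Lambda_n$ is connected, and therefore equals $\Lambda_{n-1}$. Hence
$\Lambda\setminus\Lambda_0$ is countable.

(b) Let $p\notin\Omega$. By (a) there is a linear disc centered at $p$
whose boundary circle lies in $\Omega$. This circle is contractible in
some compact set $Z\subset\Omega$. By the argument principle, an entire
function without zeros on $Z$ has no zero at $p$. So $p$ lies in the
rational hull of $Z$.

(c) A closed hypersurface is the zero set of an entire function. By the
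proof of (b), an entire function without zeros on $\Omega$ has no zeros
at all.
\end{proof}

By (c), none of the $H_n$ has analytic closure in $\CC^k$.

\section{Dimension Two}

Near a point of $H_1$ the boundary of our domain is a smooth complex
hypersurface. By \eqref{Qcharts}, the biholomorphism
$(t,s,w):X_0\to\CC^3$ extends meromorphically across it. This cannot
happen in $\CC^2$. The reason is a theorem of Nemirovski \cite{ne},
conjectured by Vitushkin: no analytic disc can be attached from the
outside to a strictly pseudoconvex domain in $\CC^2$ that is
diffeomorphic to the ball.

\begin{proposition}
Let $\Omega\subset\CC^2$ be a domain, let $G:\Omega\to\CC^2$ be a
biholomorphism, and let $V$ be a ball centered at a point
$p\in\partial\Omega$. Then $G|_{V\cap\Omega}$ has no meromorphic
extension to $V$.
\end{proposition}

\begin{proof}
Suppose that it has one. Since $\|G\|\to\infty$ at $\partial\Omega$, the
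set $V\cap\partial\Omega$ lies in the polar curve $A$ of the extension.
The set $V\setminus A$ is connected, so it lies in $\Omega$. Take a small
linear disc centered at $p$ that meets $A$ only at $p$. On this disc $G$
has a pole at $p$. So for large $R$, the point $p$ and the points of the
disc where $\|G\|\ge R$ form a closed analytic disc. It is attached
transversally from the outside to $\{\|G\|<R\}$, which is a strictly
pseudoconvex domain diffeomorphic to the ball. This contradicts
Nemirovski's theorem.
\end{proof}

A Fatou-Bieberbach domain in $\CC^2$ with a boundary of dimension less
than $3$, if there is one, must therefore come from a different
construction. We also do not know which dimensions strictly between
$2k-2$ and $2k-1$ occur when $k\ge3$.

\begin{thebibliography}{99}

\bibitem{al} E. Anders\'en and L. Lempert, \emph{On the group of
holomorphic automorphisms of $\CC^n$}, Invent. Math. 110 (1992),
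371--388.

\bibitem{da} W. Danielewski, \emph{On a cancellation problem and
automorphism groups of affine algebraic varieties}, preprint, Warsaw,
1989.

\bibitem{dls} J.-P. Demailly, L. Lempert and B. Shiffman, \emph{Algebraic
approximations of holomorphic maps from Stein domains to projective
manifolds}, Duke Math. J. 76 (1994), 333--363.

\bibitem{el} G. A. Elliott, \emph{On the classification of $C^*$-algebras
of real rank zero}, J. Reine Angew. Math. 443 (1993), 179--219.

\bibitem{fikn} A. S. Fokas, A. R. Its, A. A. Kapaev and V. Yu.
Novokshenov, \emph{Painlev\'e transcendents: the Riemann-Hilbert
approach}, Amer. Math. Soc., 2006.

\bibitem{fo} F. Forstneri\v c, \emph{Stein manifolds and holomorphic
mappings}, 2nd ed., Springer, 2017.

\bibitem{fk} F. Forstneri\v c and F. Kutzschebauch, \emph{The first
thirty years of Anders\'en-Lempert theory}, Anal. Math. 48 (2022),
489--544; arXiv:2111.08802.

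\bibitem{fr} F. Forstneri\v c and J.-P. Rosay, \emph{Approximation of
biholomorphic mappings by automorphisms of $\CC^n$}, Invent. Math. 112
(1993), 323--349.

\bibitem{fw} F. Forstneri\v c and E. F. Wold, \emph{Runge tubes in Stein
manifolds with the density property}, Proc. Amer. Math. Soc. 148 (2020),
569--575.

\bibitem{hkr} G. Huang, F. Kutzschebauch and F. Rong, \emph{Non-Runge
Fatou-Bieberbach domains in Stein manifolds with the density property and
non-tame families of Stein structures}, arXiv:2603.04903.

\bibitem{kk} S. Kaliman and F. Kutzschebauch, \emph{Criteria for the
density property of complex manifolds}, Invent. Math. 172 (2008), 71--87.

\bibitem{kapk} A. A. Kapaev and A. V. Kitaev, \emph{Connection formulae
for the first Painlev\'e transcendent in the complex domain}, Lett. Math.
Phys. 27 (1993), 243--252.

\bibitem{ma} D. Masoero, \emph{Poles of int\'egrale tritronqu\'ee and
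anharmonic oscillators. A WKB approach}, J. Phys. A 43 (2010), 095201;
arXiv:0909.5537.

\bibitem{ne} S. Yu. Nemirovski, \emph{Complex analysis and differential
topology on complex surfaces}, Russian Math. Surveys 54 (1999), 729--752.

\bibitem{ok} K. Okamoto, \emph{Sur les feuilletages associ\'es aux
\'equations du second ordre \`a points critiques fixes de P. Painlev\'e},
Japan. J. Math. 5 (1979), 1--79.

\bibitem{pw} H. Peters and E. F. Wold, \emph{Non-autonomous basins of
attraction with $4$-dimensional boundaries}, arXiv:math/0410210.

\bibitem{rr} J.-P. Rosay and W. Rudin, \emph{Holomorphic maps from
$\CC^n$ to $\CC^n$}, Trans. Amer. Math. Soc. 310 (1988), 47--86.

\bibitem{sh} B. Shiffman, \emph{On the removal of singularities of
analytic sets}, Michigan Math. J. 15 (1968), 111--120.

\bibitem{st} B. Stens\o nes, \emph{Fatou-Bieberbach domains with
$C^\infty$-smooth boundary}, Ann. of Math. 145 (1997), 365--377.

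\bibitem{v1} D. Varolin, \emph{The density property for complex manifolds
and geometric structures}, J. Geom. Anal. 11 (2001), 135--160.

\bibitem{v2} D. Varolin, \emph{The density property for complex manifolds
and geometric structures II}, Internat. J. Math. 11 (2000), 837--847.

\bibitem{wd1} E. F. Wold, \emph{Fatou-Bieberbach domains}, Internat. J.
Math. 16 (2005), 1119--1130.

\bibitem{wd2} E. F. Wold, \emph{A Fatou-Bieberbach domain in $\CC^2$
which is not Runge}, Math. Ann. 340 (2008), 775--780.

\bibitem{wd3} E. F. Wold, \emph{A long $\CC^2$ which is not Stein}, Ark.
Mat. 48 (2010), 207--210.

\bibitem{wo} C. Wolf, \emph{Dimension of Julia sets of polynomial
automorphisms of $\CC^2$}, Michigan Math. J. 47 (2000), 585--600.

\end{thebibliography}

\end{document}
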